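\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}

\title[Minimal surfaces with an even number of ends]{Embedded minimal surfaces in $\R^3$ with an even number of ends: Symmetry and existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hoffman and Meeks conjectured that a complete embedded minimal surface in $\R^3$ with finite total curvature, genus $g$ and $r\geq3$ ends exists exactly when $g\geq r-2$. We prove the existence part of this conjecture for every even $r$ and every $g\geq r-2$. The surfaces have two catenoidal ends, $r-2$ planar ends, and three mutually orthogonal planes of symmetry.
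\end{abstract}

\maketitle

\section{Introduction}

The Costa--Hoffman--Meeks surfaces \cite{C,HM} show that every positive genus occurs for a complete embedded minimal surface in $\R^3$ with finite total curvature and three ends. It is natural to ask which genera occur when there are more ends. The Finite Topology Conjecture of Hoffman and Meeks (see \cite[Conjecture 1.1]{MPR}) predicts the answer: genus $g$ and $r\geq3$ ends occur together if and only if $g\geq r-2$.

On the side of obstructions, L\'opez and Ros \cite{LR} excluded genus zero, and Meeks, P\'erez and Ros \cite{MPR} bounded $r$ by a function of $g$. On the side of existence, Wohlgemuth \cite{W} constructed examples with four ends. Kapouleas \cite{K} and Traizet \cite{T} obtained embedded examples with any number of ends by gluing, for genera that are large compared with $r$. The work closest to ours is that of Weber and Wolf \cite{WW}. It treats odd $r\geq5$ and $g\geq r-2$, but its surfaces are shown to be embedded only outside a compact set. Weber and Wolf remark that the even case has different combinatorics and requires a different treatment.

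In this paper, we settle the existence problem for an even number of ends.

\begin{mainthm}[Theorem \ref{main}]
For every even integer $r\geq4$ and every integer $g\geq r-2$, there is a complete, properly embedded minimal surface in $\R^3$ with finite total curvature, genus $g$ and $r$ ends. Two ends are catenoidal and the others are planar. The surface is invariant under the reflections in the three coordinate planes.
\end{mainthm}

Our surfaces are towers of $r$ horizontal sheets. The genus is adjusted between the two middle sheets, which are joined by a row of $g-r+3$ necks. We prove nothing here about odd $r$, or about the necessity of the condition $g\geq r-2$.

The starting point is the method of Hoffman and Meeks \cite{HM}, which was also used by Lee and Yeon \cite{LY} to prove nonexistence in $\R^4$. One passes to the quotient by the symmetries, reads off the Weierstrass data from the ends and the fixed points, and tests conformality and periods on the quotient. In \cite{LY} the symmetry group grows with the genus, so the quotient is rigid and the tests can be done by hand. We must reach every genus with a fixed group. The quotient then has many moduli, and we solve the resulting equations by degree theory.

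As in \cite{WW}, we encode the periods in flat polygonal domains and compare these domains by extremal length. Our domains are multiply connected, which leads to new equations and new degenerations. Embeddedness comes from the Jacobi field of the rotations about the vertical axis, which Choe \cite{Ch} used to estimate the index. We show that this field has one sign on the fundamental domain.

The paper is organized as follows. Section \ref{pre} fixes notation. Section \ref{flat} introduces the flat domains and the equations. Section \ref{wei} turns a solution into a minimal surface and gives a criterion for embeddedness. Section \ref{est} contains the a priori estimates, and Section \ref{ex} proves the theorem. A model computation is deferred to the Appendix.

\section{Preliminaries}\label{pre}

\subsection{Weierstrass representation}
Let $G=e^{\varphi+i\psi}$ be a nowhere vanishing holomorphic function of $w=x+iy$, and put $\theta=\psi+\frac\pi2$. Suppose that $Z=Z_1+iZ_2$ satisfies $dZ=\frac12\big(G\,dw-\overline{G^{-1}dw}\big)$, that is,
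\begin{equation}\label{dZ}
Z_x=\sinh\varphi\,e^{i\psi},\qquad Z_y=\cosh\varphi\,e^{i\theta}.
\end{equation}
Then $(Z,x)$ is a conformal minimal immersion into $\mathbb{C}\times\R$, with unit normal $(e^{i\psi}\sech\varphi,-\tanh\varphi)$. The normal components of Killing fields solve the Jacobi equation
\[
\Delta J+2|\nabla\varphi|^2\sech^2\varphi\,J=0.
\]
Rotations about the vertical axis and horizontal translations give the solutions
\begin{equation}\label{jac}
\sech\varphi\,(Z_1\cos\theta+Z_2\sin\theta)\qquad\text{and}\qquad\sech\varphi\,\cos(\theta-\theta_0),\quad\theta_0\in\R.
\end{equation}

\subsection{Capacity}
For disjoint unions $E,E'$ of boundary arcs of a surface, $\capa(E,E')$ is the infimum of the energy $\int|\nabla f|^2$ over all $f$ with $f=0$ on $E$ and $f=1$ on $E'$. It is invariant under conformal and anticonformal maps, and it equals the modulus of the family of curves joining $E$ to $E'$ \cite[Chapter 4]{A}. It increases strictly when an arc is added to $E$. We often use that the energy of a maximum or minimum of functions is at most the sum of their energies.

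\subsection{A degree lemma}
The following is a triangular form of the Poincar\'e--Miranda theorem.

\begin{lemma}\label{miranda}
Let $f=(f_1,\dots,f_N)$ be continuous on a box in $\R^N$. Suppose that for each $j$, at the points where $f_1=\dots=f_{j-1}=0$, the function $f_j$ is positive on one of the two faces $\{x_j=\mathrm{const}\}$ and negative on the other. Then $f$ has degree $\pm1$ on the box.
\end{lemma}
\begin{proof}
Deform $f_N,f_{N-1},\dots,f_1$ in turn, linearly, to $\pm(x_j-\bar x_j)$, where $\bar x$ is the center of the box and the sign matches that of $f_j$ on the two faces. By hypothesis no zero meets the boundary.
\end{proof}

\section{Flat Structure of the Fundamental Domain}\label{flat}

Fix integers $n,m\geq1$. The surface will have $2n+2$ ends and genus $2n+m-1$. Put $p=\lfloor m/2\rfloor$, and let $k_0=0$ if $m$ is odd and $k_0=1$ if $m$ is even. Positive constants $c,C,N$ depend only on $n$ and $m$ unless stated otherwise.

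\subsection{The domains $\Omega$}
Let $\mathcal P$ be the space of positive numbers
\[
a_j,\ b_j\ \ (1\leq j\leq n),\qquad \alpha_k\ \ (k_0\leq k\leq p),\qquad \ell_k\ \ (1\leq k\leq p),
\]
subject to $b_1=\sum\alpha_k=1$. Write $\rho_j=a_j/b_j$. We also use a homotopy parameter $\tau\geq0$. The case of interest is $\tau=0$.

Put $(a_{1-j},b_{1-j})=(b_j,a_j)$ for $1\leq j\leq n$. For $1-n\leq j\leq n$, let $(a_j',b_j')$ be $(a_j,b_j)$ if $j$ is even and $(a_j+\tau,b_j+\tau)$ if $j$ is odd. For $j=-n$ and $j=n+1$ all four numbers are $0$. Let $d_j=1$ for even $j$ and $d_j=-i$ for odd $j$. In the plane with coordinate $F=X+iY$, set $O_0=0$ and
\[
H_j=O_{j-1}+a_j'd_{j-1},\qquad O_j=H_j+b_j'd_j,\qquad Q_j=O_{j-1}+b_j'd_j .
\]
The rectangles $R_j=O_{j-1}H_jO_jQ_j$ form a chain descending to the right. Note that
\begin{equation}\label{sumO}
O_j+O_{-j}=0\ \text{ for even }j,\qquad O_j+O_{-j}=\tau(1-i)\ \text{ for odd }j\qquad(|j|\leq n).
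\end{equation}
For odd $j$, let $S_j$ be the quadrant $Q_j+\{X,Y\geq0\}$ with the notch $R_j$ removed.

The \emph{pieces} of $\Omega$ are the $S_j$ with $j$ odd and the $R_j$ with $j$ even, for $-n\leq j\leq n+1$. They lie on separate sheets and are ordered by $j$. We glue each nondegenerate $R_j$ to $S_{j-1}$ along its top side, and to $S_{j+1}$ along its right side. The glued segments are called \emph{openings}.

We modify the gluing in one place. Cut the right side $[0,i]$ of $R_0$, from bottom to top, into segments $J_{k_0},\dots,J_p$ of lengths $\alpha_k$. Cut the left boundary ray of $S_1$, from bottom to top, into
\[
J_0,\ I_1,\ J_1,\ \dots,\ I_p,\ J_p,\ B_0,\qquad |J_k|=\alpha_k,\quad |I_k|=\ell_k,
\]
omitting $J_0$ if $m$ is even. Glue the two copies of each $J_k$ by a translation. We call the segments $I_k$ \emph{islands}. For $k>k_0$ the two ends of $I_k$ become a single point $V_k$ of angle $3\pi$, so $I_k$ is a boundary circle.

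Apart from these circles, $\Omega$ has one boundary component. Let $P_j$ be $Q_j$ for even $j$, and the point at infinity of $S_j$ for odd $j$. Put $C_-=P_{-n}$ and $C_+=P_{n+1}$. This component consists of two arcs from $C_-$ to $C_+$.
\begin{itemize}
\item The \emph{inner edges} $T_j$, $|j|\leq n$, are separated by the vertices $H_{1-n},\dots,H_n$. The edge $T_j$ passes through $O_j$ in the direction $d_j$. If $m$ is even, $T_0$ consists of two horizontal segments joined by $I_1$, which we do not count as an inner edge.
\item The \emph{outer edges} $B_j$, $|j|\leq n$, join $P_j$ to $P_{j+1}$. The edge $B_j$ lies on the line through $O_j$ perpendicular to $T_j$.
\end{itemize}
The angle at $H_j$ is $\frac\pi2$ for even $j$ and $\frac{3\pi}2$ for odd $j$. For even $j$ with $1-n\leq j\leq n$, the angle at $P_j$ is $\frac{5\pi}2$. One of $C_\pm$ is a right-angled corner, and the other is the point at infinity of a quadrant.

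The form $dF$ and the function $X$ are single-valued on $\Omega$. So is $Y$, once the horizontal strips of $S_1$ over the islands are collapsed. Both functions are $1$-Lipschitz, which gives lower bounds for intrinsic distances. The number of vertices is fixed, so by Gauss--Bonnet an intrinsic ball of radius $t$ has area at most $Ct^2$. Hence a linear cutoff of the intrinsic distance from a set of diameter at most $t$, over a width comparable to $t$, has bounded energy. A logarithmic cutoff between the distances $t$ and $Lt$ has energy at most $C/\log L$.

Let $\Omega^*$ be $\Omega$ with its labels reversed: $j\mapsto1-j$ on the pieces and on the $H_j,P_j$, and $j\mapsto-j$ on the edges and on the $O_j$. For $1\leq j\leq n$, one of $\Omega,\Omega^*$ has a rectangle with sides $a_j,b_j$ as its $j$th piece. We call it $\Omega_j^R$. The other, $\Omega_j^S$, has a quadrant with a notch of sides $a_j+\tau,b_j+\tau$. In both, the first side lies on $T_{j-1}$ and the second on $T_j$.

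\subsection{The equations}
Apply the radial slit theorem \cite[Chapter VII]{N} to the double of $\Omega$ along its outer boundary component, and take a logarithm. This gives a conformal map $w=x+iy$ of $\Omega$ onto the strip $0<y<\pi$ minus horizontal slits, with $C_\pm\mapsto\pm\infty$. The inner edges go to $y=0$, the outer edges go to $y=\pi$, and $I_k$ goes to a slit at height $y_k$ for $k>k_0$. We normalize $w$ by $x(P_0)+x(P_1)=0$. Walking up an island corresponds to moving right along the lower side of its slit, and left along the upper side.

Since $y$ is bounded and is constant on edges, we have the gradient bound
\begin{equation}\label{grad}
|\nabla x|(z)\leq C/t
\end{equation}
whenever $\Omega$ contains a flat disc of radius $t$ about $z$, possibly after reflection in one edge.

Define
\begin{gather*}
e_k=\max_{I_k}x+\min_{I_k}x\quad(1\leq k\leq p),\\
h_j=x(H_j)+x(H_{1-j})\quad(1\leq j\leq n),\qquad q_j=x(P_j)+x(P_{1-j})\quad(2\leq j\leq n),\\
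\nu_k=\pm\big(x(V_k)-\min_{I_k}x\big)\big(\max_{I_k}x-x(V_k)\big)\quad(k_0<k\leq p).
\end{gather*}
The sign in $\nu_k$ is $+$ if $V_k$ lies on the upper side of its slit, and $-$ otherwise. The number of these functions equals $\dim\mathcal P$. They are continuous on $\mathcal P\times[0,\infty)$, because nearby domains are related by piecewise affine maps of small distortion.

We call $\Omega$ \textbf{symmetric} if $e=h=q=0$, and \textbf{balanced} if in addition $\nu=0$. A symmetric domain carries the anticonformal involution $\sigma(w)=-\bar w$, which identifies $\Omega$ with $\Omega^*$ and preserves each island. Its fixed set is $\{x=0\}$.

\begin{lemma}\label{pos}
Let $\Omega$ be symmetric, and put $\xi=\frac12(X+X\circ\sigma)$.
\begin{itemize}
\item[(1)] We have $\xi=\tau/2$ on the vertical inner edges, and $\xi=0$ on the vertical outer edges and the islands. Moreover, $\xi>0$ in the interior and on the open horizontal edges.
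\item[(2)] We have $x<0$ on the closed rectangle $R_0$ and on all earlier pieces.
\item[(3)] The heights $y_k$ increase with $k$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The boundary values follow from \eqref{sumO}. The function $\xi$ is harmonic and bounded below, and its normal derivative vanishes on the horizontal edges. The maximum principle and the Hopf lemma give the claim.

(2) At a fixed point of $\sigma$ we have $\xi=X$. Since $X\leq0$ on $R_0$, (1) leaves only the points $V_k$ as possible fixed points in $R_0$. In a conformal boundary chart at $V_k$, the function $X$ vanishes to third order. If $V_k$ were fixed, so would $\xi$, contradicting the Hopf lemma. Thus $x$ has no zero on $R_0$, and $x(P_0)<0$. The maximum principle extends the inequality to the earlier pieces.

(3) The set $\{x>0\}$ is simply connected, and its boundary meets the islands in order of height. By (2) it lies in $S_1$ and the later pieces, so its boundary also meets the islands in their order along the left ray of $S_1$.
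\end{proof}

\section{Weierstrass Data and Embeddedness}\label{wei}

Throughout this section $\Omega$ is balanced. By Lemma \ref{pos}(2), each $V_k$ is the left tip of its slit.

\subsection{Conformality and periods}
\begin{lemma}\label{data}
There is $\mu>0$ such that $G=\mu^{-1}dF/dw$ satisfies $G\circ\sigma=1/\overline G$. The function $\theta=\arg G+\frac\pi2$ has a bounded branch with boundary values
\[
\begin{array}{c|c|c|c}
B_j,\ j\text{ odd}&T_j,\ j\text{ odd};\ \text{upper sides}&T_j,\ j\text{ even}&B_j,\ j\text{ even};\ \text{lower sides}\\ \hline
-\pi/2&0&\pi/2&\pi
\end{array}
\]
Here the sides are those of the slits, and $\theta=0$ on $I_1$ if $m$ is even. The function $Z$ in \eqref{dZ} is single-valued. It can be normalized so that $Z\circ\sigma=Z$ and:
\begin{itemize}
\item $Z_1=0$ on the vertical outer edges and the islands, and $Z_2=0$ on the horizontal outer edges;
\item $Z_1=\tau/2\mu$ on the vertical inner edges, and $Z_2=\tau/2\mu$ on the horizontal inner edges.
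\end{itemize}
Each $Z_l$ is positive in the interior and on the open edges on which it is not constant.
\end{lemma}
\begin{proof}
The angles of $\Omega$ determine the orders of $dF/dw$. The order is $\mp\frac12$ at $H_j$ and $\pm\frac32$ at $P_j$, with the upper sign for even $j$. It is $\frac12$ at a left tip and $-\frac12$ at a right tip. At $C_\pm$ the function behaves like $e^{w/2}$ or $e^{-w/2}$. Hence $\theta$ is single-valued and bounded. It has the stated values, except possibly for a shift by a multiple of $2\pi$ on each slit.

Suppose that some shift is positive. Then a regular level set of $\theta$ separates the slits with the largest shift from the rest of the boundary. The flux of $\theta$ across it is nonzero, which is impossible because $\log|dF/dw|$ is single-valued. Negative shifts are excluded in the same way.

The boundary values are $\sigma$-invariant, so $\theta\circ\sigma=\theta$. Therefore $|dF/dw|\cdot|dF/dw|\circ\sigma$ is a constant, which we call $\mu^2$. It follows that
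\[
dZ=\frac1{2\mu}\,(dF+\sigma^*dF).
\]
Since $\sigma$ reverses the loop around each slit, this form has no periods. We take $Z_1=\xi/\mu$. Along the boundary arc from $T_0$ through $C_+$ to $B_1$, the function $2\mu Z_2$ differs by a constant from $Y+Y\circ\sigma$, computed in the coordinates of the pieces. So \eqref{sumO} gives the values of $Z_2$. Positivity follows as in Lemma \ref{pos}.
\end{proof}

\subsection{Monotonicity along level curves}
\begin{lemma}\label{mono}
The function $\eta=Z_1\cos\theta+Z_2\sin\theta$ is positive in the interior of $\Omega$. Hence $|Z|$ is strictly increasing in $y$ on every vertical segment of the slit strip.
\end{lemma}
\begin{proof}
We first check that $\liminf\eta\geq0$ at every boundary point. On the edges, $\eta$ is $0$ or $\tau/2\mu$. At the vertices on $y=0$, the limit values of $\theta$ lie in $[0,\frac\pi2]$. At a tip they lie in $[0,\pi]$, and $Z_1\to0$. This settles the finite points.

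Since $\eta\circ\sigma=\eta$, it suffices to consider the ends where $G=\infty$. At such an end $P_j$, with coordinate $w_0$, integration gives $Z=-(w-w_0)G+o(1)$. There is no constant term because the two adjacent edges lie in the two coordinate axes. Thus
\[
\eta=|G|(\pi-y)+o(1).
\]
At the end $C_\pm$ where $G=\infty$, we have $Z=\pm G+z_*+o(1)$. Here $z_*=\frac{\tau}{2\mu}e^{i\theta_*}$, and $\theta_*$ is the value of $\theta$ on the adjacent inner edge. The limit values of $\theta$ differ from $\theta_*$ by at most $\frac\pi2$, and $\eta=\frac\tau{2\mu}\cos(\theta-\theta_*)+o(1)$. This proves the claim.

Now $\eta>0$ wherever $0\leq\theta\leq\frac\pi2$, because $Z_1,Z_2>0$. So on a component $D$ of $\{\eta<0\}$, either $\frac\pi2<\theta<\pi$ or $-\frac\pi2<\theta<0$. Choose $\theta_0=\frac{3\pi}4$ or $\theta_0=-\frac\pi4$ accordingly, so that $\cos(\theta-\theta_0)\geq1/\sqrt2$ on $D$. The quotient $\eta/\cos(\theta-\theta_0)$ of the two Jacobi fields \eqref{jac} satisfies the minimum principle on $D$. It is negative in $D$ and has nonnegative lower limit on $\partial D$, a contradiction.

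Hence $\eta\sech\varphi$ is a nonnegative, nonzero Jacobi field. It is superharmonic, and therefore positive. Finally, $\partial_y|Z|^2=2\eta\cosh\varphi$.
\end{proof}

Let $f_k^+(x)$ and $f_k^-(x)$ be the values of $Z_2=|Z|$ on the upper and lower sides of the $k$th slit. They are even functions that agree at the tips. We call $\Omega$ \textbf{simple} if $f_k^+>f_k^-$ between the tips, for every slit.

\begin{lemma}\label{simple}
The simple domains form an open and closed subset of the set of balanced domains in $\mathcal P\times[0,\infty)$.
\end{lemma}
\begin{proof}
By \eqref{dZ}, $(f_k^\pm)'=\mp\sinh\varphi$ on the two sides. Since $\varphi\to+\infty$ at the right tip, we have $f_k^+>f_k^-$ near the tips, locally uniformly in the parameters. This gives openness.

On both sides of a slit $\eta=0$, and $\eta_y=\cosh\varphi\pm f_k^\pm\varphi_x$ because $\theta_y=\varphi_x$. The Hopf lemma gives $\eta_y>0$ on the upper side and $\eta_y<0$ on the lower side. That is,
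\[
f_k^+(f_k^+)''<1+\big((f_k^+)'\big)^2,\qquad f_k^-(f_k^-)''>1+\big((f_k^-)'\big)^2 .
\]
In a limit of simple domains we have $f_k^+\geq f_k^-$. At an interior point of contact these inequalities would give $(f_k^+-f_k^-)''<0$, which is impossible. This gives closedness.
\end{proof}

\subsection{The complete surface}
\begin{prop}\label{surface}
If $\tau=0$ and $\Omega$ is balanced and simple, then $(Z,x)$ extends by reflection to a complete, properly embedded minimal surface of finite total curvature and genus $2n+m-1$. It has two catenoidal ends and $2n$ planar ends, and it is symmetric in the three coordinate planes.
\end{prop}
\begin{proof}
By Lemma \ref{data}, every edge and island is mapped into one of the planes $Z_1=0$, $Z_2=0$, and the surface meets that plane orthogonally. Reflection in these planes gives a map defined on a closed Riemann surface $\Sigma$, made of four copies of $\Omega$, minus the points $P_j$ and $C_\pm$. The third symmetry is induced by $\sigma$.

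At the vertices and tips use the coordinate $z=(w-w_0)^{1/2}$, and at $C_\pm$ use $z=e^{\mp w/2}$. At a tip or a vertex on $y=0$, both forms $G^{\pm1}dw$ are holomorphic and one of them is nonzero, so the point is regular. At the $2n$ points $P_j$ other than $C_\pm$, one of them has a double pole without residue and $dw=2z\,dz$, so the end is planar. At $C_\pm$, $G$ has a simple zero or pole and $dw$ has a simple pole, so the end is catenoidal. Thus the immersion is complete and proper, with finite total curvature.

The domain $\Omega$ has $p-k_0$ holes, and its outer boundary component has $4n+2+2k_0$ vertices. Hence
\[
\chi(\Sigma)=4(1-p+k_0)-(4n+2+2k_0).
\]
Since $m=2p+1-k_0$, the genus is $2n+m-1$.

Fix $x$. By Lemma \ref{mono}, $|Z|$ increases along the vertical line between the slits. By simplicity, it jumps upward across each slit. So $(Z,x)$ is injective on $\Omega$, including its boundary. By Lemma \ref{data}, it maps the interior into the open wedge $Z_1,Z_2>0$ and the open edges into the open faces of the wedge. Therefore the four copies meet only where they are glued.
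\end{proof}

\section{A Priori Estimates}\label{est}

\subsection{The rectangles}
The estimates in this subsection are uniform in $\tau$, $\alpha_k$ and $\ell_k$.

\begin{lemma}\label{gap}
For $1\leq j<n$, the capacity $\capa(T_j,B_j)$ equals
\[
\frac2\pi\log^+\frac{a_{j+1}+\tau}{a_j}+O(1)\ \text{ in }\Omega_j^R,\qquad
\frac2\pi\log^+\frac{b_j+\tau}{b_{j+1}}+O(1)\ \text{ in }\Omega_j^S .
\]
\end{lemma}
\begin{proof}
The two cases differ by reversing the order of the pieces, so we treat the first. Scale so that $a_j=1$, and let $A$ be the scaled value of $a_{j+1}+\tau$. The $(j+1)$st piece contains a quadrant with apex $O_j$. One side of this quadrant consists of the opening $[O_j,P_j]$, of length $1$, followed by $B_j$. The other side begins with a segment of $T_j$ of length $A$. Quarter circles about $O_j$ give the lower bound.

For the upper bound we use four functions.
\begin{itemize}
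\item $\beta$ is a linear cutoff of the intrinsic distance from $P_j$, equal to $1$ up to $\frac14$ and to $0$ beyond $\frac12$.
\item $\vartheta$ is the polar angle in the quadrant, vanishing on the side that meets $T_j$, and extended by $0$.
\item $\gamma$ is a cutoff of $|F-O_j|$, equal to $0$ up to $1$ and to $1$ beyond $\frac54$.
\item $\omega$ is a cutoff of the intrinsic distance from $O_j$, equal to $0$ up to $\max(1,A)$ and to $1$ beyond twice this distance.
\end{itemize}
Put $f=\max\{\beta,\min(2\vartheta/\pi,\gamma),\omega\}$ on the pieces after the $j$th, and $f=\beta$ on the others. Then $f=0$ on $T_j$ and $f=1$ on $B_j$. The angular term contributes at most $\frac2\pi\log^+A+C$ to the energy, and the other terms at most $C$.
\end{proof}

Let $T_j^<$ and $T_j^>$ be the unions of the inner edges before and after $H_j$. Let $B_j^<$ and $B_j^>$ be the unions of the outer edges before and after $P_j$. Put
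\[
\mathcal A_j=\capa(T_j^<,B_j^>),\qquad \mathcal A_j'=\capa(T_j^>,B_j^<)\quad(j\geq2).
\]
For a sequence of parameters in which the $\alpha_k$ converge, let $J_l$ be the last opening with positive limiting length, and put
\[
\mathcal A_1'=\capa(T_1^>,E),\qquad E=I_{l+1}\cup\dots\cup I_p\cup B_0 .
\]

\begin{lemma}\label{aspect}
Along such a sequence the following hold eventually.
\begin{itemize}
\item[(1)] If $\rho_j\to\infty$ and $a_{j-1}/(a_j+\tau)\to0$, then $\mathcal A_j$ is larger in $\Omega_j^R$ than in $\Omega_j^S$.
\item[(2)] If $\rho_j\to0$ and $b_{j+1}/(b_j+\tau)\to0$, then $\mathcal A_j'$ is larger in $\Omega_j^R$ than in $\Omega_j^S$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We use the model domains $\mathcal N(\rho)$ and $\mathcal D(\rho)$ of the Appendix. In $\Omega_j^S$, the $j$th piece is similar to $\mathcal N(\rho')$, where $\rho'=(a_j+\tau)/(b_j+\tau)\in[1,\rho_j]$. Let $f_0$ be its extremal function. The openings to the preceding piece have intrinsic diameter at most $a_{j-1}$, and they lie at distance at least $a_j+\tau$ from the ray on which $f_0=1$. So there is a logarithmic cutoff $\chi$ of energy $o(1)$ that is $0$ on these openings and $1$ on this ray. Extend $\min(f_0,\chi)$ by $0$ to the earlier pieces and by $1$ to the later ones. This gives $\mathcal A_j\leq\capa\mathcal N(\rho')+o(1)$.

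In $\Omega_j^R$, the rectangle and the quadrant with apex $O_j$ form a copy of $\mathcal D(\rho_j)$. The preceding piece contains a square attached along an opening that covers at least the fraction $1/(p+1)$ of the step. Restricting test functions to this subdomain and using Lemma \ref{model}, we get $\mathcal A_j\geq\capa\mathcal D(\rho_j)+c$. Lemma \ref{model} now gives (1).

(2) For $j\geq2$ the argument is the same, with the order of the pieces reversed. Let $j=1$, so that $a_1\to0$ and $b_1=1$.

In $\Omega_1^S=\Omega$, the union of $T_1\cap S_1$ and the opening to $R_2$ has diameter at most $2(1+\tau)$. Its distance from $E$ is at least $\max(\tau,\alpha_l)$. A linear cutoff, extended by $0$ to the later pieces, shows that $\mathcal A_1'$ is bounded.

In $\Omega_1^R$, put $\varepsilon=\alpha_{l+1}+\dots+\alpha_p\to0$. For $\max(a_1,\varepsilon)<t<\alpha_l$, start on $T_1$ and cross the rectangle horizontally to the point of $J_l$ at distance $t$ from its upper end. Continue along the semicircle centered at that end. This curve terminates on $E$, except for a set of values of $t$ of measure at most $\varepsilon$. Hence $\mathcal A_1'\geq c\log\big(\alpha_l/\max(a_1,\varepsilon)\big)-C\to\infty$.
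\end{proof}

\begin{prop}\label{rect}
For every symmetric domain, $C^{-1}\leq a_j,b_j\leq C$ for $1\leq j\leq n$.
\end{prop}
\begin{proof}
In a symmetric domain, each of the capacities above has the same value in $\Omega_j^R$ and $\Omega_j^S$. Take a sequence in which the $\alpha_k$ converge and each $\rho_j$ converges in $[0,\infty]$.

Suppose that $j$ is the last index with $\rho_j\to0$. If $j<n$ and $b_{j+1}\geq c(b_j+\tau)$ along a subsequence, Lemma \ref{gap} gives $a_{j+1}\leq Ca_j$. Then $\rho_{j+1}\to0$, contrary to the choice of $j$. So Lemma \ref{aspect}(2) applies and gives a contradiction.

Suppose that $j$ is the first index with $\rho_j\to\infty$. If $j>1$ and $a_{j-1}\geq c(a_j+\tau)$ along a subsequence, Lemma \ref{gap} gives $b_{j-1}\leq Cb_j$. Then $\rho_{j-1}\to\infty$, contrary to the choice of $j$. If $j=1$, then $a_0/a_1=1/\rho_1\to0$. So Lemma \ref{aspect}(1) applies and gives a contradiction.

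Thus the $\rho_j$ are bounded above and below. By Lemma \ref{gap}, the difference
\[
\log^+\frac{a_{j+1}+\tau}{a_j}-\log^+\frac{a_j+\tau}{a_{j+1}}
\]
is bounded. Its absolute value is at least $|\log(a_{j+1}/a_j)|$. Since $b_1=1$, the proposition follows.
\end{proof}

\subsection{The islands and the openings}
\begin{lemma}\label{long}
For every symmetric domain, $\ell_k\leq C(1+\tau)\delta_k^{-N}$, where $\delta_k=\alpha_k+\dots+\alpha_p$.
\end{lemma}
\begin{proof}
Quarter circles about $Q_1$ give
\[
\capa(I_k,B_1)\geq\frac2\pi\log\frac{\ell_k}{C(1+\tau)+\ell_1+\dots+\ell_{k-1}} .
\]
By symmetry, the left side equals $\capa(I_k,B_{-1})$. On $R_0$, let $f$ be the normalized polar angle about $P_0$, equal to $1$ on the top side and to $0$ on the right side. Extend $f$ by $1$ to the earlier pieces and by $0$ to the later ones. Take its maximum with a linear cutoff that is $1$ within distance $\delta_k/2$ of $P_0$ and $0$ beyond $\delta_k$. This shows $\capa(I_k,B_{-1})\leq C\log(2/\delta_k)$. The lemma follows by induction on $k$.
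\end{proof}

In the rest of this section we fix $K<\infty$, assume $\tau\leq K$, and allow constants to depend on $K$.

\begin{lemma}\label{short}
For every $\alpha>0$ there are $t_0,c_0>0$ with the following properties. Let $\Omega$ be symmetric, and let an opening $J_k$ with $\alpha_k\geq\alpha$ meet an island $I$ at the point $z_0\in S_1$. Then $x<0$ on the part of $S_1$ within Euclidean distance $t_0$ of $z_0$. Moreover, $|I|\geq t_0$ and $\min_Ix\leq-c_0$. In every symmetric domain, $x\leq-c_0$ at $H_0$ and at some point of $B_{-1}$.
\end{lemma}
\begin{proof}
The half-disc about $z_0$ in $S_1$ and the quarter-disc in $R_0$ that adjoins it along $J_k$ form a sector of angle $\frac{3\pi}2$. Its radius is bounded below in terms of $\alpha$. If the half-disc meets $T_0$, we first extend $\xi$ and $X$ evenly across $T_0$. Use polar coordinates $(t,\vartheta)$, with $\vartheta=0$ in the direction of $I$.

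Since $X\geq-C$ on $\Omega$, we have $\xi\geq\frac12(X-C)$. By Harnack's inequality, $\xi\geq c$ in the middle of the sector. Comparison with harmonic measure then gives
\[
\xi\geq c\,t^{2/3}\sin(2\vartheta/3)
\]
near $z_0$. On the half-disc, $X=t\sin\vartheta$. So $\xi>X$ there for $t<t_0$, and $\sigma$ has no fixed point in this region. By Lemma \ref{pos}(2), $x<0$ on it. A fixed curve of $\sigma$ ends on $I$, so $|I|\geq t_0$.

Take a crosscut of $S_{-1}$ from $T_{-1}$ to $B_{-1}$, of bounded length and at a definite distance from the vertices. The function $-x$ is positive and harmonic near it, with zero normal derivative on the edges. Its flux through the crosscut is $\pi$. Hence $-x\geq c$ on the crosscut. Harnack's inequality carries this bound to $H_0$, and through $J_k$ to the point of $I$ at distance $t_0/2$ from $z_0$.
\end{proof}

The next lemma will prevent the openings from closing.

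\begin{lemma}\label{tips}
Consider a sequence of symmetric domains with $\min_k\alpha_k\to0$. After passing to a subsequence, there is $k>k_0$ such that $\nu_k$ and $\alpha_{k-1}-\alpha_k$ are nonzero and have the same sign.
\end{lemma}
\begin{proof}
We may assume that the $\alpha_k$ converge. Let $J_s,\dots,J_{s'}$ be a maximal run of openings whose lengths tend to $0$, and let $\varepsilon$ be their total length. Put $y'=y_s$ if $s>k_0$, and $y'=0$ otherwise. Put $y''=y_{s'+1}$ if $s'<p$, and $y''=\pi$ otherwise. At least one of $s>k_0$ and $s'<p$ holds. By Lemma \ref{pos}(3), $y'<y''$.

\emph{Step 1: $y''-y'\geq c/\log(1/\varepsilon)$.} Let $J_l$ be the longest opening of the run, and put
\[
E=T_0\cup I_1\cup\dots\cup I_l,\qquad E'=I_{l+1}\cup\dots\cup I_p\cup B_0\cup B_{-1}.
\]
By Lemma \ref{short}, for $-c_0<x<0$ the vertical segment from height $y'$ to height $y''$ begins on $E$ and ends on $E'$. It therefore contains a subsegment joining $E$ to $E'$ in $\Omega$. Hence $\capa(E,E')\geq c_0/(y''-y')$.

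For an upper bound we use Lipschitz functions of the polar angle about the midpoint of $J_l$. On $R_0$, take one that is $0$ on the bottom side and on the right side below the midpoint, and $1$ on the top side and on the rest of the right side. Extend it by $1$ to the earlier pieces. On $S_1$ and the later pieces, take one that is $0$ below the horizontal line through the midpoint and $1$ on the upward vertical ray.

Raise the resulting function to $1$ within distance $\alpha_l/4$ of the midpoint. On $S_1$ and the later pieces, also raise it to $1$ outside a disc containing $E\cap S_1$. By Lemma \ref{long}, this disc can be taken of radius $C\varepsilon^{-N}$. We obtain $\capa(E,E')\leq C\log(1/\varepsilon)$, which proves Step 1.

\emph{Step 2.} Center polar coordinates $(t,\vartheta)$ at a point of the run in $R_0$. Choose $P_0$ if $s'=p$, and $O_0$ if $s=k_0$. For $2\varepsilon<t<t_0/2$, continue the circles from $R_0$ through the neighboring openings until they meet the boundary of $\Omega$. By Lemma \ref{short} they fill an annular sector of angle $\Theta\in\{\frac{3\pi}2,\frac{5\pi}2,3\pi\}$. We have $y=y'$ on one side of it and $y=y''$ on the other. Since $y$ is bounded and $\pi/\Theta\geq\frac13$, separation of variables gives
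\[
y=y'+(y''-y')\frac\vartheta\Theta+O\Big(\varepsilon^{1/6}\sin\frac{\pi\vartheta}\Theta\Big)\qquad\text{on the arc }t=\sqrt\varepsilon .
\]
By Step 1, $y'<y<y''$ on the open arc.

\emph{Step 3.} Suppose $s>k_0$. The arc begins on $I_s$, just above its lower end, and by Step 2 it begins on the upper side of the slit. Walking down $I_s$ from there to $V_s$, we move to the right along the upper side. We do not reach the right tip, since $x<0$ on the way by Lemma \ref{short}. Hence $\nu_s>0$, and also $\alpha_{s-1}-\alpha_s>0$.

If $s=k_0$, then $s'<p$. The same argument at the other end of the arc gives $\nu_{s'+1}<0$, and also $\alpha_{s'}-\alpha_{s'+1}<0$.
\end{proof}

For $0\leq\lambda\leq1$, define a map on $\mathcal P$ by
\[
\Phi_{\tau,\lambda}=\Big(e,\ h,\ q,\ \big((1-\lambda)\nu_k+\lambda(\alpha_{k-1}-\alpha_k)\big)_{k_0<k\leq p}\Big).
\]

\begin{prop}\label{compact}
The zero set of $\Phi$ in $\mathcal P\times[0,K]\times[0,1]$ is compact.
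\end{prop}
\begin{proof}
Proposition \ref{rect} bounds the $a_j$ and $b_j$. Lemma \ref{tips} bounds the $\alpha_k$ from below. Lemmas \ref{long} and \ref{short} then bound the $\ell_k$ from above and from below.
\end{proof}

\section{Existence for Even $r$ and $g\geq r-2$}\label{ex}

\begin{thm}\label{main}
For every even $r\geq4$ and every $g\geq r-2$, there is a complete, properly embedded minimal surface in $\R^3$ of finite total curvature and genus $g$, with two catenoidal ends and $r-2$ planar ends, which is symmetric in the three coordinate planes.
\end{thm}

The plan is as follows. In Subsection \ref{degree} we compute the degree of $\Phi_{\tau,1}$ for large $\tau$. In Subsection \ref{ovals} we show that balanced domains are simple for large $\tau$. In Subsection \ref{end} we let $\tau$ decrease to $0$.

\subsection{Degree computation}\label{degree}
\begin{prop}\label{deg}
For all sufficiently large $\tau$, the degree of $\Phi_{\tau,1}$ on $\mathcal P$ is $\pm1$.
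\end{prop}
\begin{proof}
The last block of $\Phi_{\tau,1}$ is affine and vanishes exactly when the $\alpha_k$ are equal. We fix these values and consider the remaining equations in the order
\[
e_1,\dots,e_p,\ h_1,\ q_2,\ h_2,\ \dots,\ q_n,\ h_n .
\]
We pair $e_k$ with $\ell_k$, $h_j$ with $\rho_j$, and $q_{j+1}$ with $a_{j+1}/a_j$. The box is
\[
1\leq\ell_k\leq\Lambda^k\tau,\qquad M^{-1}\leq\rho_j\leq M,\qquad L^{-1}\leq a_{j+1}/a_j\leq L .
\]
We choose $M,\Lambda,L,\tau$ large, in this order, and verify the hypothesis of Lemma \ref{miranda}.

\emph{The equations $h_j$.} Suppose that the preceding equations hold. Then the slit strips of $\Omega$ and $\Omega^*$ coincide, and so do their points $P_j$. As $H_j$ moves to the right, $\mathcal A_j$ increases strictly and $\mathcal A_j'$ decreases strictly. For $j=1$ we have $E=B_0$, which is the same arc in both strips. So $h_j$ has the sign of $\mathcal A_j(\Omega)-\mathcal A_j(\Omega^*)$, and the sign opposite to that of $\mathcal A_j'(\Omega)-\mathcal A_j'(\Omega^*)$.

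By Lemma \ref{aspect}, there is $M$ such that $h_j$ has opposite signs on the faces $\rho_j=M^{\pm1}$ whenever $a_{j-1}/(a_j+\tau)$ and $b_{j+1}/(b_j+\tau)$ are at most $1/M$. This holds on the box for large $\tau$.

\emph{The equations $e_k$.} Here $O(1)$ depends on $M$, and $O_\Lambda(1)$ also on $\Lambda$. We allow $0<\ell_k\leq\Lambda^k\tau$. By \eqref{grad}, and the maximum principle near the vertices and the short islands, $x=x(P_0)+O(1)$ within distance $1$ of $R_0$.

On the union of $S_1$ and the later pieces, let $U$ be the harmonic function that vanishes on the openings $J_k$, has zero normal derivative on the edges, and differs from $x$ by a bounded function. Then $U\geq0$ and $x=U+x(P_0)+O(1)$. Since $x(P_0)+x(P_1)=0$, we obtain
\begin{equation}\label{ek}
e_k=\max_{I_k}U-U(P_1)+O(1).
\end{equation}
The fluxes of $U$ through the openings $J_k$ are positive and add up to $\pi$. In particular, $U$ satisfies \eqref{grad} away from these openings.

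Consider the mean of $U$ over the semicircle of radius $t\in[1,\tau/2]$ about the midpoint of an opening $J_k$, reflecting in $T_0$ if necessary. Its derivative with respect to $\log t$ is $1/\pi$ times the enclosed flux. By \eqref{grad}, the mean is $O(1)$ for $t=1$ and $U(P_1)+O_\Lambda(1)$ for $t=\tau/2$. Using the opening with the largest flux, we get
\begin{equation}\label{UP}
U(P_1)\geq\frac{\log\tau}{p+1}-O_\Lambda(1).
\end{equation}
If $\ell_k\leq1$, then $U=O(1)$ on $I_k$. So \eqref{ek} and \eqref{UP} give $e_k<0$ for large $\tau$.

Now let $\ell_k=\Lambda^k\tau$, and let $\phi$ be the total flux through $J_k,\dots,J_p$. The semicircles about $J_k$ enclose no earlier opening, so
\[
U(P_1)\leq\frac\phi\pi\log\tau+O_\Lambda(1).
\]
With \eqref{UP}, this gives $\phi\geq\pi/(2p+2)$ for large $\tau$.

Consider next the mean of $U$ over the quarter circle of radius $t\geq t_1=10\Lambda^{k-1}\tau$ about $Q_1$. It is nonincreasing in $t$ and tends to $U(P_1)$. For $t\leq\Lambda^k\tau$, its derivative with respect to $\log t$ is $-2\phi/\pi$. The quarter circle of radius $t_1$ ends on $I_k$, and $U$ has bounded oscillation on it. Hence
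\[
e_k\geq\frac1{p+1}\log\frac\Lambda{10}-O(1),
\]
which is positive for large $\Lambda$.

\emph{The equations $q_{j+1}$.} Here $O(1)$ depends on $M$ and $\Lambda$. In $\Omega_j^R$, the flux $\pi$ crosses a quadrant between the radii $a_j$ and $\tau$. Taking means over quarter circles and using \eqref{grad}, we find
\[
x(P_{j+1})-x(P_j)=2\log(\tau/a_j)+O(1).
\]
In $\Omega_j^S$, the same difference is $2\log(\tau/a_{j+1})+O(1)$. Thus, if the preceding equations hold,
\[
q_{j+1}=\pm2\log(a_{j+1}/a_j)+O(1),
\]
with a sign depending only on $j$. This gives the required signs for large $L$.

Finally, for large $M,\Lambda,L$ every zero of $\Phi_{\tau,1}$ lies in the box. Indeed, Proposition \ref{rect} controls the rectangles, Lemma \ref{long} gives $\ell_k<\Lambda\tau$, and we have just seen that $e_k=0$ forces $\ell_k>1$. Lemma \ref{miranda} completes the proof.
\end{proof}

\subsection{Simplicity for large $\tau$}\label{ovals}
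\begin{prop}\label{large}
For all sufficiently large $\tau$, every balanced domain is simple.
\end{prop}
\begin{proof}
We first bound $\mu$. At the vertices $H_0$ and $H_1$, with coordinates $w_0$ and $w_1$, write
\[
|F-H_0|\sim A_0|w-w_0|^{1/2},\qquad |F-H_1|\sim A_1|w-w_1|^{3/2}.
\]
Since $\sigma$ exchanges these vertices, $\mu^2=\frac34A_0A_1$.

The function $y$ is at least $\pi$ times the harmonic measure of $B_{-1}$ in $R_0\cup S_{-1}$, and at least $\pi$ times that of $B_1$ in $S_1$. By Proposition \ref{rect}, in polar coordinates we obtain
\[
y\geq c\,t^2\sin2\vartheta\ \text{ near }H_0,\qquad y\geq c\,(t/\tau)^{2/3}\sin(2\vartheta/3)\ \text{ near }H_1 .
\]
Thus $A_0\leq C$ and $A_1\leq C\tau$, so that $\mu\leq C\sqrt\tau$.

On the ray $X=\tau/2$ in $S_1$, \eqref{grad} gives $|dF/dw|\geq c\tau$. So $\varphi>0$ there when $\tau$ is large. Consider the region $S_1\cap\{X\leq\tau/2,\ x\geq0\}$. By Lemma \ref{pos}(2) it does not meet the openings $J_k$. On $\{x=0\}$ we have $\varphi=0$. On the edges, $\varphi$ has zero normal derivative. At the right tips, at $P_1$, and at the corner $O_0$ if $m$ is even, $\varphi\to+\infty$.

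By the minimum principle, $\varphi\geq0$ in this region, and in particular on the right half of each slit. There $(f_k^+-f_k^-)'\leq0$, with strict inequality near the tip. Hence $f_k^+>f_k^-$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
Put $n=(r-2)/2$ and $m=g-r+3$, so that $n,m\geq1$ and $g=2n+m-1$. Choose $K$ so large that Propositions \ref{deg} and \ref{large} hold at $\tau=K$. By Proposition \ref{compact} and homotopy invariance, $\Phi_{K,0}$ has degree $\pm1$.

The balanced domains with $0\leq\tau\leq K$ are the zeros of $\Phi_{\tau,0}$, and they form a compact set. By Lemma \ref{simple}, the simple ones form an open and closed subset. So the degree of $\Phi_{\tau,0}$ on a small neighborhood of this subset is independent of $\tau$. At $\tau=K$ the subset contains all the zeros, and hence this degree is $\pm1$. It follows that there is a balanced, simple domain with $\tau=0$. Proposition \ref{surface} gives the required surface. \qed

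\section{Appendix}

We compare the two model domains used in Lemma \ref{aspect}. For $a,b>0$ and $\rho=a/b$, let
\begin{align*}
\mathcal N(\rho)&=\{X,Y>0\}\setminus\big([0,b]\times[0,a]\big),& E&=\{b\}\times[0,a],& E'&=\{0\}\times[a,\infty),\\
\mathcal D(\rho)&=\{X,Y>0\}\setminus\big([0,b]\times[a,\infty)\big),& E&=\{0\}\times[0,a],& E'&=\{b\}\times[a,\infty).
\end{align*}
The capacity of either domain means $\capa(E,E')$. We call $[0,b]\times\{a\}$ the \emph{step}.

\begin{lemma}\label{model}
There is a constant $c_*$ such that $\capa\mathcal N(\rho)$ and $\capa\mathcal D(\rho)$ are both equal to $\frac1\pi\log\rho+c_*+o(1)$ as $\rho\to\infty$. Both are continuous in $\rho$. If a square is attached to $\mathcal D(\rho)$ along a subinterval of the step of length at least $b/(p+1)$, then for large $\rho$ the capacity increases by at least $c>0$.
\end{lemma}
\begin{proof}
Map a half-plane onto each domain so that $E$ corresponds to $[0,1]$ and $E'$ to $[1+\varepsilon,\infty)$. The Schwarz--Christoffel map has derivative proportional to
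\[
\zeta^{-1/2}\Big(\frac{\zeta-1}{\zeta-1-\varepsilon}\Big)^{\pm1/2},
\]
with the sign $+$ for $\mathcal N$ and $-$ for $\mathcal D$. For both signs, $\rho\to\infty$ forces $\varepsilon\to0$. With this normalization, $a\to2$ and $b\sim\pi\varepsilon/2$. The capacity is the same function of $\varepsilon$ in both cases, namely $\frac1\pi\log(16/\varepsilon)+o(1)$ \cite[Chapter 4]{A}. This proves the assertions about $\mathcal N$ and $\mathcal D$.

For the last assertion, scale so that $b=1$ and translate the step to a fixed position. Let $f_0$ and $f$ be the extremal functions before and after the square is attached. The increase in capacity is
\[
\int_{\mathcal D(\rho)}|\nabla(f-f_0)|^2+\int_{\text{square}}|\nabla f|^2 .
\]
Suppose that this tends to $0$ along a sequence with $\rho\to\infty$. A subsequence of the functions $f_0$ converges to a harmonic function that equals $0$ and $1$ on the two vertical edges and has zero normal derivative on the step. Since both integrals tend to $0$, the limit is constant on a subinterval of the step. By unique continuation it is constant, a contradiction.
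\end{proof}

\end{document}
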